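\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Solenoidal variations and the interior regularity of planar incompressible neo-Hookean minimizers}
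\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $W^{1,2}$-minimizers of the planar Dirichlet energy under the constraint $\det\nabla u=1$ are smooth away from their isolated branch points. In particular, injective minimizers are diffeomorphisms. Nothing is assumed about the size of the data, the gradient or the pressure. The underlying second-order estimate comes from a test field made solenoidal by the Bogovskii operator. As a preliminary result, we show that area-preserving Sobolev homeomorphisms are local $W^{1,p}$-limits of area-preserving diffeomorphisms for all $1\le p<\infty$.
\end{abstract}

\section{Introduction}

This paper deals with the interior regularity of energy minimizing deformations of an incompressible neo-Hookean body in plane strain. Such a deformation minimizes
\begin{equation}\label{energy}
E(u;\Omega):=\int_\Omega \tfrac12|\nabla u|^2-f\cdot u\,dx\qquad\text{subject to}\quad\det\nabla u=1,
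\end{equation}
and it formally solves
\begin{equation}\label{system}
-\Delta u+(\cof\nabla u)\nabla\Pi=f,\qquad \det\nabla u=1\qquad\text{in }\Omega.
\end{equation}
The open set $\Omega\subset\R^2$ is the reference configuration, $u:\Omega\to\R^2$ is the deformation, $\Pi$ is the pressure and $f$ is a given body force. The linearization of \eqref{system} at the identity is the Stokes system.

Minimizers exist in $W^{1,2}$ (see \cite{Ball77}), but their regularity is a long-standing open problem (see \cite{Ball02}). To our knowledge, it was not known whether a general minimizer is $C^1$ on any open set. Bauman, Owen and Phillips \cite{BOP} obtained smoothness of solutions assumed to lie in $W^{2,r}$, $r>2$, as well as maximum principles and a priori bounds for classical solutions. Evans and Gariepy \cite{EG} proved partial regularity of minimizers assumed to be Lipschitz continuous and non-degenerate. Further conditional results are in \cite{CK,Kar}. The method of difference quotients meets two obstacles. Localized variations violate the constraint, and the differentiated equation contains the term $\Pi\cof\nabla\partial_ku$, which is of top order and has no sign.

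Here we show, without any a priori assumption, that every minimizer is regular at each point near which it is injective (Theorem~\ref{main}). The remaining points are isolated, and they do not occur for injective boundary data (Corollary~\ref{dirichlet}). We start from the idea of K\v repela and R\r u\v zi\v cka \cite{KR} for the $p$-Stokes system: correct a localized second-order test field by a Bogovskii solution, so that the pressure drops out of the estimate. In place of the second difference quotient we use $\nabla^\perp\theta$, where $\theta$ is the rotation angle of $\nabla u$. Its corrected localization
\begin{equation}\label{test}
\xi^2\nabla^\perp\theta-\B\big(\nabla(\xi^2)\cdot\nabla^\perp\theta\big)
\end{equation}
controls the second derivatives by the $L^4$-norm of $\nabla u$. We combine this with an integral version of the maximum principles of \cite{BOP} and obtain an a priori estimate that needs only the energy (Theorem~\ref{apriori}).

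To apply this estimate to a minimizer, we approximate it by regular equilibria. The field $\nabla^\perp\theta$ generates the mean curvature flow of the graph of $u$, which exists for all times by a theorem of Wang \cite{Wang}. We use this flow to improve minimizing sequences, in the spirit of \cite{MMS}, and we select the given minimizer by a penalization, as in \cite{CL}. This requires the density of smooth area-preserving maps (Theorem~\ref{density}), an incompressible counterpart of the results in \cite{IKO,HP}. Our theorem is confined to the interior, to two dimensions and to the energy \eqref{energy}.

\section{Preliminaries}

\subsection{Notation}
The letters $C,c$ stand for positive constants whose values may vary. We write $B_r(x)$ for open discs, $B_r:=B_r(0)$, $D:=B_1$, and $2B$ for the concentric double of a disc $B$. Mean values are denoted by $\fint$ and the length of a curve by $\len$. We identify $\R^2$ with $\mathbb C$ and put $\partial:=\frac12(\partial_1-i\partial_2)$, $\bar\partial:=\frac12(\partial_1+i\partial_2)$ and $\nabla^\perp:=(-\partial_2,\partial_1)$. Unless stated otherwise, embeddings and diffeomorphisms are $C^\infty$ and preserve orientation.

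We use the following iteration lemma \cite[Lemma 6.1]{Giusti}. If $\phi\ge0$ is bounded on $[R,2R]$, then
\begin{equation}\label{iter}
\phi(r)\le\tfrac12\phi(r')+\frac{A}{(r'-r)^k}\ \text{ for all }R\le r<r'\le2R\quad\Longrightarrow\quad\phi(R)\le \frac{C(k)A}{R^k}.
\end{equation}

\subsection{Divergence equation}
Let $U$ be a disc or an annulus $B_{2r}(x)\setminus\overline{B_r(x)}$. For $g\in L^2(U)$ with mean value zero, the Bogovskii operator gives $\B g\in W^{1,2}_0(U)$ with
\[
\dv\B g=g,\qquad\|\nabla\B g\|_2\le C\|g\|_2 ,
\]
where $C$ is an absolute constant (see \cite[Section III.3]{Galdi}).

\subsection{Area-preserving maps}
A homeomorphism $u:U\to u(U)$ of planar open sets is \emph{area-preserving} if it preserves orientation and Lebesgue measure. If also $u\in W^{1,1}_\loc$, then $u$ is differentiable a.e., $\det\nabla u=1$, and $v:=u^{-1}$ belongs to $W^{1,1}_\loc$ with $\nabla v\circ u=(\nabla u)^{-1}$ (see \cite{HK}). In particular $|\nabla v|\circ u=|\nabla u|$.

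Conversely, let $u\in W^{1,2}_\loc$ satisfy $\det\nabla u=1$ a.e. By \cite{IS}, $u$ is locally a homeomorphism followed by a non-constant holomorphic function. Hence $u$ is continuous and open, and its \emph{branch set}, the set of points near which it is not injective, is discrete and relatively closed. Wherever $u$ is injective, it is area-preserving by the area formula. For a $W^{1,2}$-homeomorphism $w$ we also have the Courant--Lebesgue estimate
\begin{equation}\label{CL}
\big(\diam w(B_r(x))\big)^2\le\frac{C}{\log(r'/r)}\int_{B_{r'}(x)}|\nabla w|^2,\qquad r<r'.
\end{equation}

\begin{lem}\label{extend}
An area-preserving embedding $w$ of a closed disc extends to an area-preserving diffeomorphism of $\R^2$ which is the identity outside a bounded set.
\end{lem}
\begin{proof}
Let the disc be centered at $0$. The maps $\tau w(0)+\tau^{-1}(w(\tau\,\cdot)-w(0))$, $0<\tau\le1$, join $w$ to the linear map $\nabla w(0)$, which can be joined to $\Id$ in $SL(2)$. The velocity of this isotopy is solenoidal on the moving disc, so it has a stream function. Extend the stream function with compact support and take the flow of its rotated gradient.
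\end{proof}

\subsection{Second derivatives}
For a map $u$ with $\det\nabla u=1$ we set
\[
F:=\nabla u,\quad m:=|F|^2,\quad \partial u=:ae^{i\theta},\quad\mu:=\frac{\bar\partial u}{\partial u},\quad G:=(\Id+F^\top F)^{-1},
\]
where $a=|\partial u|$. If $\lambda\ge1$ and $\lambda^{-1}$ are the singular values of $F$, then $2a=\lambda+\lambda^{-1}$. Moreover, $m=4a^2-2\ge2$, $|\bar\partial u|^2=a^2-1$ and $\operatorname{tr}G=1$. We further define
\begin{gather*}
X(u):=\sum_{i,j,k}G_{ij}\,\partial_i\partial_ku\cdot\partial_j\partial_ku,\\
N(u):=F^\top\Delta u-\tfrac12\nabla m,\qquad Y(u):=|\Delta u|^2-|\nabla^2u|^2 .
\end{gather*}
If $u\in W^{2,2}_\loc$, then $\dv N=Y$ in the sense of distributions.

\begin{df}
The class $\XX(U)$ consists of the area-preserving homeomorphisms $u$ on $U$ such that $u\in W^{2,r}_\loc(U)$ for all $r<2$ and $X(u)\in L^1_\loc(U)$.
\end{df}

For $u\in\XX(U)$, the gradients of $u$ and $u^{-1}$ are locally in every $L^q$, $q<\infty$. Thus the chain rule holds for compositions of $W^{1,r}$-functions, $r>1$, with these maps.

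\begin{lem}\label{algebra}
Let $u\in\XX(U)$ and $v:=u^{-1}$. Then $v\in\XX(u(U))$, and a.e.\ in $U$
\begin{gather}
X(v)\circ u=X(u),\qquad N(v)\circ u=-\Delta u,\label{inverse}\\
|\nabla\theta|+|\nabla\log a|+a|\nabla\mu|+a^{-1}\big(|\nabla^2u|+|N|\big)\le C\sqrt X,\label{coercive}\\
N=2\nabla^\perp\theta-2\operatorname{Im}\big(a^2\bar\mu\,\nabla^\perp\mu\big),\label{jacobian}\\
F\nabla^\perp\theta=\sum_{i,j}G_{ij}\partial_i\partial_ju,\qquad X=F^\top\Delta u\cdot\nabla^\perp\theta-\tfrac12Y,\label{bernstein}\\
mY-N\cdot\nabla m\le|N|^2.\label{sign}
\end{gather}
\end{lem}
\begin{proof}
The formulas are invariant under constant rotations of the domain and of the target. So we may assume $F=\operatorname{diag}(\lambda,\lambda^{-1})$, $\lambda\ge1$, at the point in question. Put
\[
(b_1,b_2,b_3,b_4):=(\partial_{11}u^1,\ \partial_{22}u^1,\ \partial_{11}u^2,\ \partial_{22}u^2).
\]
Differentiating the constraint gives $\partial_{12}u^1=-\lambda^2b_4$ and $\partial_{12}u^2=-\lambda^{-2}b_1$. It follows that
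\begin{align*}
(1+\lambda^2)X&=(1+\lambda^{-2}+\lambda^{-4})b_1^2+\lambda^2b_2^2+b_3^2+(\lambda^2+\lambda^4+\lambda^6)b_4^2,\\
Y&=2\big(b_1b_2+b_3b_4-\lambda^{-4}b_1^2-\lambda^4b_4^2\big),\\
N&=\big(\lambda^{-3}b_1+\lambda b_2,\ \lambda^{-1}b_3+\lambda^3b_4\big),\\
\nabla m&=2\big((\lambda-\lambda^{-3})b_1,\ (\lambda^{-1}-\lambda^3)b_4\big),\\
2a\nabla\theta&=\big(b_3+\lambda^2b_4,\ -\lambda^{-2}b_1-b_2\big),\\
2a^2\nabla\mu&=\big(2\lambda^{-1}b_1+i(\lambda^{-1}b_3-\lambda^3b_4),\ -2\lambda b_4+i(\lambda b_2-\lambda^{-3}b_1)\big),
\end{align*}
and $\mu=(\lambda-\lambda^{-1})/(2a)$. In particular $|b_1|+|b_3|\le C\lambda\sqrt X$ and $|b_2|+\lambda^2|b_4|\le C\sqrt X$. This gives \eqref{coercive}, while \eqref{jacobian} and \eqref{bernstein} follow by substitution.

By the chain rule, $v\in W^{2,r}_\loc$ for $r<2$. Passing from $u$ to $v$ replaces $\lambda$ by $\lambda^{-1}$ and $(b_1,\dots,b_4)$ by $-(\lambda^{-3}b_1,\lambda b_2,\lambda^{-1}b_3,\lambda^3b_4)$. This yields \eqref{inverse}. Finally, we express $b_2$ and $b_3$ through $N$ and find
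\[
mY-N\cdot\nabla m=-4m\lambda^{-4}b_1^2+4\lambda^{-3}b_1N_1-4m\lambda^4b_4^2+4\lambda^3b_4N_2
\le\frac{\lambda^{-2}N_1^2+\lambda^2N_2^2}{m}\le|N|^2.\qedhere
\]
\end{proof}

The second formula in \eqref{bernstein} is a form of Bernstein's identity for planar elliptic operators. By \eqref{coercive}, the $S^1$-valued map $\partial u/a$ lies in $W^{1,2}_\loc$. Hence $\theta$ can be chosen in $W^{1,2}_\loc$ on every disc, and $\nabla^\perp\theta$ is solenoidal.

\begin{lem}\label{compact}
Let $U$ be a disc or a square. Let $u_j\in\XX(U)$ be bounded in $W^{1,2}(U)$, with $\int_UX(u_j)\le C$. Then a subsequence converges in $W^{1,q}(U)$ for all $q<\infty$. The limit $u$ lies in $W^{2,r}(U)$ for all $r<2$, and $\int_UX(u)\le C$.
\end{lem}
\begin{proof}
By \eqref{coercive}, $\log a(u_j)$ is bounded in $W^{1,2}$. By Trudinger's inequality, $a(u_j)$ is bounded in every $L^q$. Using \eqref{coercive} again, $u_j$ is bounded in $W^{2,r}$, which gives the compactness. The integrand $X$ is a nonnegative quadratic form in $\nabla^2u$ with coefficients continuous in $\nabla u$. Hence its integral is lower semicontinuous.
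\end{proof}

\subsection{Mean curvature flow}
Let $\DD_L$ be the set of area-preserving diffeomorphisms $w$ of $\R^2$ for which $w-\id$ is $L\mathbb Z^2$-periodic. The graph of $w$ has the metric $G^{-1}$ and the area element $2a\,dx$. We need the following case of the results in \cite{Wang}, namely that of flat tori.

\begin{thm}[Wang]\label{wang}
For each $w\in\DD_L$, the mean curvature flow of the graph of $w$ exists smoothly for all $t\ge0$ and consists of graphs of maps $w^t\in\DD_L$. The function $\eta:=1/a(w^t)$ satisfies $\LL\eta=\eta\,(2|A|^2-|H|^2)\ge0$. Here $\LL$ is the heat operator of the moving surface, $A$ its second fundamental form and $H$ its mean curvature.
\end{thm}

In the coordinate $x$ one has $\LL=\partial_t-\sum G_{ij}\partial_i\partial_j$ and $\LL w^t=0$. By \eqref{bernstein}, $\partial_tw^t=F\nabla^\perp\theta$. Since $\operatorname{tr}G=1$ and $Y=\dv N$, we obtain on a period square $T$
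\begin{equation}\label{dissipation}
|\partial_tw^t|^2\le X(w^t),\qquad\frac d{dt}\int_T\tfrac12|\nabla w^t|^2=-\int_TX(w^t).
\end{equation}
The function $|x-x_0|^2+|w^t(x)-y_0|^2+4t$ is annihilated by $\LL$, so its minimum does not decrease. Therefore
\begin{equation}\label{distance}
\text{each point of the graph of $w^t$ is within $2\sqrt t$ of the graph of $w$.}
\end{equation}
Finally, let $\phi\ge0$ be compactly supported in $x$ and satisfy $\LL\phi\le0$. The first variation of area and Huisken's weighted monotonicity formula (see \cite[Theorem 4.13]{Ecker}) give
\begin{equation}\label{huisken}
\int\phi(\cdot,t)\,a(w^t)\le\int\phi(\cdot,0)\,a(w),\qquad
\sup_x\phi(x,t)\le\frac1{2\pi t}\int\phi(\cdot,0)\,a(w).
\end{equation}

\section{Smooth approximation}

\begin{thm}\label{density}
Let $1\le p<\infty$, let $u\in W^{1,p}_\loc(\Omega)$ be an area-preserving homeomorphism, and let $B$ be a disc with $\overline{2B}\subset\Omega$. Then there are area-preserving diffeomorphisms $u_k$ of $\R^2$, each equal to the identity outside a bounded set, which converge to $u$ uniformly on $B$ and in $W^{1,p}(B)$.
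\end{thm}

We first treat $p=1$ by modifying a map on small cells. The following lemma handles a single cell.

\begin{lem}\label{cell}
Let $v:\overline D\to\R^2$ be an embedding and $\Lambda:=\len v(\partial D)$.
\begin{itemize}
\item[\rm(i)] There is an embedding $\tilde v$, equal to $v$ near $\partial D$, with $\det\nabla\tilde v=\det\nabla v$ and $\int_D|\nabla\tilde v|\le C\Lambda$. The constant $C$ is absolute.
\item[\rm(ii)] For all $\Lambda_0,\eps>0$ there is $\delta>0$ with the following property. If $\det\nabla v=1$, $\Lambda\le\Lambda_0$ and $|v-\id|\le\delta$, then $\tilde v$ can be chosen with $\int_D|\nabla\tilde v-\Id|\le\eps$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Step 1: a map with the right image and Jacobian.} Put $\rho:=\det\nabla v$. Let $h:D\to v(D)$ be a Riemann map. It extends to a diffeomorphism of the closures (see \cite[Theorems 3.5, 3.6]{Pom}). The densities $|h'|^2$ and $\rho$ are smooth and positive on $\overline D$ and have the same mass. By the regularity theory for optimal transport between uniformly convex domains \cite{Caf,Del,Urb}, there is a convex $\varphi\in C^\infty(\overline D)$ such that $\psi:=\nabla\varphi$ is a diffeomorphism of $\overline D$ and $\rho(\psi)\det\nabla\psi=|h'|^2$.

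The map $w:=h\circ\psi^{-1}$ has the image $v(\overline D)$ and the Jacobian $\rho$. The sum of the singular values of $\nabla w$ is $2|\partial w|$, so a change of variables gives
\[
\int_D|\nabla w|\le\int_D2|\partial w|=\int_D|h'|\,\Delta\varphi .
\]
We have $\Delta\varphi\ge0$ and $|\psi|\le1$. By the divergence theorem, $\int_{D\cap B_r(x)}\Delta\varphi\le2\pi r$ for every disc $B_r(x)$. Carleson's embedding theorem \cite[Theorem 9.3]{Duren} states that
\begin{equation}\label{carleson}
\int_D|h'|\,d\nu\le C\sup_{x\in\partial D,\ r>0}\frac{\nu(D\cap B_r(x))}{r}\int_{\partial D}|h'|
\end{equation}
for every measure $\nu\ge0$ on $D$. Since $\int_{\partial D}|h'|=\Lambda$, we get $\int_D|\nabla w|\le C\Lambda$.

\emph{Step 2: the boundary values.} The diffeomorphism $\Phi:=w^{-1}\circ v$ of $\overline D$ preserves $\rho\,dx$. For $x=re^{is}$ near $\partial D$ we use the coordinates $s$ and $t:=\int_r^1\rho(r'e^{is})r'\,dr'$, in which this measure is $ds\,dt$. Write $\Phi(s,t)=(s',t')$. Near $\partial D$ we have $\partial t'/\partial t>0$, so $(s,t')$ are coordinates there as well. The form $(t-t')\,ds+(s'-s)\,dt'$ is closed, and its restriction to $\{t'=0\}$ vanishes. Hence there is a generating function $S(s,t')$, periodic in $s$, with $S(s,0)=0$ and
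\begin{equation}\label{generating}
s'=s+S_{t'},\qquad t=t'+S_s,\qquad 1+S_{st'}>0 .
\end{equation}
We choose the lift of the angle $s'$ so that $\omega:=\max_s|S_{t'}(s,0)|\le2\pi$.

Take $\chi\in C_0^\infty([0,\infty))$ with $\chi\ge0$, $\chi(t)=t$ near $0$ and $-c\le\chi'\le1$, such that $\chi'$ is first non-increasing and then non-decreasing. Here $c\in(0,1)$ is so small that $c|S_{st'}|\le\frac12$ near $t'=0$. For small $\tau>0$ let
\[
S^\tau(s,t'):=S\big(s,\tau\chi(t'/\tau)\big).
\]
Then $1+S^\tau_{st'}=1+\chi'S_{st'}$ is bounded below by a positive constant independent of $\tau$. Thus \eqref{generating}, with $S^\tau$ in place of $S$, defines a diffeomorphism $\Phi^\tau$ which preserves $\rho\,dx$. It equals $\Phi$ near $\partial D$, and it is the identity outside a collar of width $O(\tau)$. Put $\tilde v:=w\circ\Phi^\tau$.

As $\tau\to0$ we have $S^\tau_{ss}=O(\tau)$, $S^\tau_{st'}=O(1)$ and $S^\tau_{t't'}=\tau^{-1}\chi''(t'/\tau)S_{t'}(s,0)+O(1)$. So all first derivatives of $\Phi^\tau$ stay bounded, except $\partial s'/\partial t$. Along the radius with angle $s$, the angle $s'$ equals $s+\chi'(t'/\tau)S_{t'}(s,0)$ up to $O(\tau)$. This expression stays in $[s-\omega,s+\omega]$ and takes each value on at most two monotone pieces. Integrating along radii, we obtain
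\begin{equation}\label{collar}
\int_D|\nabla\tilde v-\nabla w|\le2\int_0^{2\pi}\!\!\int_{s-\omega}^{s+\omega}\Big|\frac{d}{d\sigma}w(e^{i\sigma})\Big|\,d\sigma\,ds+O(\tau)=4\omega\Lambda+O(\tau).
\end{equation}
This proves (i).

\emph{Step 3: proof of \rm(ii).} It suffices to consider a sequence $v_j\to\id$, converging uniformly, with $\det\nabla v_j=1$ and $\Lambda_j\le\Lambda_0$. Normalize $h_j(0)=0$, $h_j'(0)>0$ and $\varphi_j(0)=0$. By Rad\'o's theorem \cite[Theorem 2.11]{Pom}, $h_j\to\id$ uniformly on $\overline D$. Since $\int_D|h_j'|^2=\pi$, we also have $|h_j'|^2\to1$ in $L^1(D)$. Every limit of the convex functions $\varphi_j$ therefore has a gradient that preserves Lebesgue measure on $D$. By the uniqueness in Brenier's theorem \cite{Bre}, this gradient is $\id$. Hence $\psi_j\to\id$ pointwise in $D$.

The convergence is uniform on $\overline D$. Indeed, if $x_j\to x$ and $\psi_j(x_j)\to x^*$, then monotonicity gives $(x^*-y)\cdot(x-y)\ge0$ for all $y\in\overline D$, and $y=\frac12(x+x^*)$ shows $x^*=x$. Thus $\delta_j:=\max|\psi_j-\id|\to0$. Consequently $w_j\to\id$ uniformly, and we may take $\omega_j\to0$.

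The divergence theorem now gives $\int_{D\cap B_r(x)}\Delta\varphi_j\le Cr(\delta_j+r)$. Fix a small $\sigma>0$. By covering with discs of radius $2\sigma$, the supremum in \eqref{carleson} is at most $C(\delta_j+\sigma)$ for the measure $\Delta\varphi_j\,dx$ restricted to $\{|x|>1-\sigma\}$. On $\{|x|\le1-\sigma\}$ we have $|h_j'|\to1$ uniformly, and $\int_D\Delta\varphi_j\le2\pi$. Letting first $j\to\infty$ and then $\sigma\to0$, we see that $a_j:=|\partial w_j|$ satisfies $\limsup_j\int_Da_j\le\pi$.

On the other hand, $a_j\ge1$ and $\int_D\partial w_j\to\pi$. Hence $a_j-1\to0$ and $a_j-\operatorname{Re}\partial w_j\to0$ in $L^1(D)$. Since
\[
|\bar\partial w_j|^2=(a_j+1)(a_j-1),\qquad|\partial w_j-a_j|^2=2a_j(a_j-\operatorname{Re}\partial w_j),
\]
H\"older's inequality shows $\nabla w_j\to\Id$ in $L^1(D)$. Now (ii) follows from \eqref{collar}.
\end{proof}

\begin{prop}\label{p1}
Theorem \ref{density} holds for $p=1$.
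\end{prop}
\begin{proof}
Let $B$ be centered at $0$. By Lemma \ref{extend}, it is enough to construct embeddings of $\overline B$.

\emph{Step 1.} We construct area-preserving embeddings $v_k$ of $\overline B$ which converge uniformly to $u$ and satisfy
\begin{equation}\label{dominated}
\limsup_{k\to\infty}\int_K|\nabla v_k|\le C\int_K|\nabla u|\qquad\text{for every compact }K\subset\overline B .
\end{equation}
By the theorem of Hencl and Pratelli \cite{HP}, there are diffeomorphisms $h_j$, in general not area-preserving, which converge to $u$ uniformly and in $W^{1,1}(2B)$.

Fix $k$. Choose $g\in C(\overline{2B})$ with $\int_{2B}\big||\nabla u|-g\big|\le1/k$. Choose $\ell\le1/k$ so small that $g$ oscillates by at most $1/k$ on squares of side $\ell$. By Fubini's theorem, a square grid of mesh $\ell$ can be placed so that the integral of $\ell\big||\nabla u|-g\big|$ over the grid lines in $2B$ is at most $C/k$, and so that a subsequence of $h_j$ converges to $u$ in $W^{1,1}$ on these lines. For $\ell$ small there is a closed square $Q_0$, made of grid cells, which lies in $2B$ and contains $\overline B$ in its interior. For large $j$ and every family $\mathcal F$ of cells in $Q_0$,
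\begin{equation}\label{grid}
\sum_{Q\in\mathcal F}\ell\len h_j(\partial Q)\le C\sum_{Q\in\mathcal F}\int_Q|\nabla u|+\frac Ck .
\end{equation}
Since $|u(\partial Q)|=0$, uniform convergence gives $|h_j(Q)|\to\ell^2$. Fix functions $\beta_Q\in C_0^\infty(\operatorname{int}Q)$ with integral $1$ and put
\[
\rho_j:=1+\sum_Q\big(|h_j(Q)|-\ell^2\big)\beta_Q .
\]
Then $\rho_j\to1$ in $C^2(Q_0)$, and $q:=\det\nabla h_j-\rho_j$ has mean value zero on every cell.

We change the Jacobian to $\rho_j$ by Moser's method \cite{Moser}. Let $I_i$ be the grid intervals in the variable $x_1$. Take $\beta_i\in C_0^\infty(I_i)$ with integral $1$, and let $q_i(x_2):=\int_{I_i}q\,dx_1$. Integrating from the left and from the lower side of $Q_0$, define
\[
Z^1:=\int^{x_1}\Big(q-\sum_i\beta_iq_i\Big),\qquad Z^2:=\sum_i\beta_i(x_1)\int^{x_2}q_i .
\]
The field $Z$ is smooth and tangent to all grid lines, and $\dv Z=q$. The time-one flow $\Phi$ of $-Z/(\rho_j+\tau q)$, $0\le\tau\le1$, therefore preserves each cell, and $\det\nabla(h_j\circ\Phi)=\rho_j$.

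In each cell $Q$ choose a square $Q'$ with rounded corners. It is the image of $\overline D$ under an embedding with gradient bounded by $C\ell$. We take $Q'$ so close to $Q$ that $\int_{Q\setminus Q'}|\nabla(h_j\circ\Phi)|\le\ell\len h_j(\partial Q)$ and $\len h_j(\Phi(\partial Q'))\le2\len h_j(\partial Q)$. Applying Lemma \ref{cell}(i) on each $Q'$, we obtain an embedding $\tilde h_j$ of $Q_0$ with
\[
\det\nabla\tilde h_j=\rho_j,\qquad\tilde h_j(Q)=h_j(Q),\qquad\int_Q|\nabla\tilde h_j|\le C\ell\len h_j(\partial Q).
\]
The map $\Psi_j(x):=(\int_0^{x_1}\rho_j(s,x_2)\,ds,\,x_2)$ has Jacobian $\rho_j$ and tends to $\id$ in $C^1$. Put $v_k:=\tilde h_j\circ\Psi_j^{-1}$ with $j=j(k)$ sufficiently large. These maps are area-preserving and converge uniformly to $u$. Estimate \eqref{dominated} follows from \eqref{grid}, applied to the cells within distance $\ell$ of $K$.

\emph{Step 2.} Let $\eps\in(0,\frac12)$. Almost every $x\in B$ is a point of differentiability of $u$ and a Lebesgue point of $\nabla u$. At such a point put $F:=\nabla u(x)$. Let $\delta$ be given by Lemma \ref{cell}(ii) for the tolerance $\eps/|F|$ and for $\Lambda_0:=C|F|^2/\eps$, with a large absolute constant $C$. For all small $r$,
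\[
\fint_{B_r(x)}|\nabla u-F|\le\eps,\qquad\sup_{y\in B_r(x)}|u(y)-u(x)-F(y-x)|\le\frac{\delta r}{4|F|}.
\]
By Vitali's theorem, finitely many disjoint discs $B_{r_i}(x_i)\subset B$ of this kind, with $r_i\le\eps$, cover $B$ up to measure $\eps$. Write $F_i:=\nabla u(x_i)$.

For large $k$, \eqref{dominated} provides radii $r_i'\in((1-\eps)r_i,r_i)$ with $\len v_k(\partial B_{r_i'}(x_i))\le C|F_i|r_i/\eps$. So Lemma \ref{cell}(ii) applies to $y\mapsto(r_i'F_i)^{-1}(v_k(x_i+r_i'y)-u(x_i))$. We can thus change $v_k$ inside each $B_{r_i'}(x_i)$ to obtain an area-preserving embedding $\tilde v_k$ with
\[
\int_{B_{r_i'}(x_i)}|\nabla\tilde v_k-F_i|\le\eps r_i^2 .
\]
The compact set $K:=\overline B\setminus\bigcup_iB_{(1-\eps)r_i}(x_i)$ has measure at most $C\eps$. By \eqref{dominated},
\[
\limsup_{k\to\infty}\int_B|\nabla\tilde v_k-\nabla u|\le C\eps+C\int_K|\nabla u| .
\]
Moreover, $\limsup_k\sup_B|\tilde v_k-u|\le\max_i\diam u(B_{r_i}(x_i))$. Both bounds tend to zero with $\eps$.
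\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $p>1$, $B=B_r$, and choose $B'=B_{r'}$ with $r'>r$ and $\overline{2B'}\subset\Omega$. Let $v_k$ be given by Proposition \ref{p1} for $B'$. Changing $v_k$ far away from $B'$, we may assume $v_k\in\DD_{L_k}$. Let $v_k^s$ be the flow from Theorem \ref{wang}, and put $a_k^s:=a(v_k^s)$ and $a:=a(u)$.

Fix $\eps\in(0,\frac12)$ and $t\in(0,1)$. The barrier
\[
b(x,s):=\eps^{-1}\exp\Big(\frac{|x|^2-r'^2}{\sqrt t}+(2+4r'^2)\frac st\Big)
\]
satisfies $\LL b\ge0$ in $B'$, because $\operatorname{tr}G=1$. Also $b\ge\eps^{-1}$ on $\partial B'$. Let $\Gamma\ge0$ be convex, non-increasing and Lipschitz on $[0,\infty)$, and zero on $[\eps^{-1},\infty)$. By Theorem \ref{wang}, $\phi:=\Gamma(1/a_k^s+b)$ is a subsolution with compact support in $B'$. Hence \eqref{huisken} applies, after smoothing $\Gamma$ if necessary. The function $\tau\mapsto\tau\Gamma(1/\tau)$ is Lipschitz on $[1,\infty)$ and $a_k^0\to a$ in $L^1(B')$. Therefore
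\begin{equation}\label{initial}
\limsup_{k\to\infty}\int_{B'}\phi(\cdot,0)\,a_k^0\le\int_{B'}a\,\Gamma(1/a).
\end{equation}

First take $\Gamma(\tau):=(1-M\tau)_+$ with $M:=1+(t^{-1}\int_{B'}a^p)^{1/(p-1)}$. The right-hand side of \eqref{initial} is then $\int_{B'}(a-M)_+\le t$. The second estimate in \eqref{huisken} gives $\phi(\cdot,t)\le\frac12$ for large $k$, that is,
\[
1/a_k^t+b(\cdot,t)\ge1/(2M)\qquad\text{in }B'.
\]
As $t\to0$, the number $M$ grows polynomially in $1/t$, while $b(\cdot,t)\le C\eps^{-1}e^{-c/\sqrt t}$ in $B$. So for small $t$ we have $b(\cdot,t)\le\eps/(2M)$ in $B$, and hence $1/a_k^t\ge(1-\eps)(1/a_k^t+b)$ there.

Next take $\Gamma(\tau):=(\tau^{1-p}-\eps^{p-1})_+$ for $\tau\ge1/(2M)$, continued to the left by its tangent. Then $\Gamma(\tau)\le\tau^{1-p}$ for all $\tau>0$. The first estimate in \eqref{huisken}, together with \eqref{initial} and $a_k^t\ge1$, gives
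\[
\big((1-\eps)^{p-1}-\eps^{p-1}\big)\limsup_{k\to\infty}\int_B(a_k^t)^p\le\int_{B'}a^p .
\]
By \eqref{distance}, $\limsup_k\sup_B|v_k^t-u|\to0$ as $t\to0$. Letting $t\to0$, $\eps\to0$ and $r'\to r$, we select a diagonal sequence $u_k$ which converges uniformly to $u$ on $B$ and satisfies $\limsup\|\partial u_k\|_{L^p(B)}\le\|\partial u\|_{L^p(B)}$.

By uniform convexity, $\partial u_k\to\partial u$ in $L^p(B)$. Then $|\bar\partial u_k|=(|\partial u_k|^2-1)^{1/2}$ converges to $|\bar\partial u|$ in $L^p(B)$, so $\bar\partial u_k\to\bar\partial u$ strongly as well. Lemma \ref{extend} completes the proof.
\end{proof}

\section{Equilibrium equation}

\begin{df}
Let $U$ be a disc and $f\in L^\infty(U)$. A map $u\in\XX(U)$ is an \emph{equilibrium with force $f$} if
\begin{equation}\label{inner}
\int_UF^\top F:\nabla\varphi-f\cdot F\varphi=0\qquad\text{for all }\varphi\in C_0^\infty(U)\text{ with }\dv\varphi=0 .
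\end{equation}
\end{df}

The left-hand side of \eqref{inner} is the derivative at $\tau=0$ of $E(u\circ\Phi_\tau;U)$, where $\Phi_\tau$ is the flow of $\varphi$. Since $\dv(F^\top F)=F^\top\Delta u+\frac12\nabla m$, an equilibrium has a pressure $\Pi\in W^{1,r}_\loc(U)$, $r<2$, with
\begin{equation}\label{pressure}
F^\top(\Delta u+f)=\nabla\Pi .
\end{equation}
This is \eqref{system}. Following \cite{BOP}, we use the functions $\zeta:=\frac12m-\Pi$ on $U$ and $\tilde\zeta:=\Pi\circ v$ on $u(U)$, where $v:=u^{-1}$. By \eqref{pressure} and \eqref{inverse},
\begin{equation}\label{zeta}
\nabla\zeta=-N(u)-F^\top f,\qquad\nabla\tilde\zeta=-N(v)+f\circ v,\qquad\zeta+\tilde\zeta\circ u=\tfrac12m .
\end{equation}

We prove two results on equilibria. The first is qualitative, and the second is an a priori estimate in which no norm of second derivatives appears on the right-hand side.

\begin{thm}\label{regular}
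Every equilibrium satisfies $u\in W^{2,q}_\loc(U)$ and $\Pi\in W^{1,q}_\loc(U)$ for all $q<\infty$. If $f\in C^{k,\gamma}_\loc(U)$ with $k\ge0$ and $0<\gamma<1$, then $u\in C^{k+2,\gamma}_\loc(U)$.
\end{thm}

\begin{thm}\label{apriori}
Let $R\le1\le K$ and $d>0$. Let $u$ be an equilibrium in $B_{4R}$ with a force satisfying $|f|\le K$. Assume that
\[
K^2\int_{B_{4R}}|\nabla u|^2\le1,\qquad\dist\big(u(B_{2R}),u(\partial B_{3R})\big)\ge d .
\]
Then $\int_{B_{R/2}}X(u)\le C(R,K,d)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{regular}]
After a translation, let $\overline{B_{3R}}\subset U$. In this proof the constants may depend on $u$, $\Pi$, $f$ and $R$.

\emph{Step 1: a pointwise bound.} We exploit the Jacobian structure in \eqref{jacobian}, as in Wente's inequality \cite{Wente}. Let $(w,z)$ be either $(u,\zeta)$ or $(v,\tilde\zeta)$. In this step $a,\theta,\mu,N,X$ refer to $w$. In both cases $|\nabla z+N|\le Ca$. Let $\sigma\le1$, and let $B_\sigma(x)$ lie in $B_{2R}$ or in $u(B_{2R})$, respectively. Put $M_\sigma a(x):=\sup_{s\le\sigma}\fint_{B_s(x)}a$.

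Fix a radial $\beta\in C_0^\infty(B_1\setminus\overline{B_{1/2}})$ with integral $1$, and let $\beta_s:=s^{-2}\beta((\cdot-x)/s)$ for $s\le\sigma$. Then $\beta_{s/2}-\beta_s=\dv Z_s$, where $Z_s$ is a radial field supported in $A_s:=B_s(x)\setminus B_{s/4}(x)$, with $|Z_s|\le C/s$. Since $Z_s$ is a gradient, it is orthogonal in $L^2$ to $\nabla^\perp\theta$ and to $\nabla^\perp\mu$. Let $c_s$ be the mean value of $a^2\bar\mu$ on $A_s$. From \eqref{jacobian} we get
\[
\Big|\int z(\beta_{s/2}-\beta_s)\Big|\le\frac Cs\int_{A_s}|a^2\bar\mu-c_s|\,|\nabla\mu|+Cs\,M_\sigma a(x).
\]
By \eqref{coercive}, $|\nabla(a^2\bar\mu)|\le Ca^2\sqrt X$ and $|\nabla\mu|\le Ca^{-1}\sqrt X$. The Sobolev--Poincar\'e inequality with exponents $4$ and $\frac43$ and H\"older's inequality bound the first term by
\[
C\Big(\fint_{B_s(x)}a^8\Big)^{1/4}\Big(\fint_{B_s(x)}a^{-4}\Big)^{1/4}\int_{A_s}X .
\]
Since $\nabla\log a\in L^2_\loc$, Trudinger's and Jensen's inequalities bound the product of the two mean values by $C\exp\fint_{B_s(x)}\log a\le CM_\sigma a(x)$. Hence
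\begin{equation}\label{telescope}
\Big|\int z(\beta_{s/2}-\beta_s)\Big|\le C\Big(s+\int_{A_s}X\Big)M_\sigma a(x).
\end{equation}
Summing over $s=2^{-j}\sigma$, $j\ge0$, we obtain $|z(x)|\le C\sigma^{-2}+CM_\sigma a(x)$ at Lebesgue points of $z$.

\emph{Step 2: $\nabla u$ is bounded and $\Pi$ is continuous.} Let $R\le r<r'\le2R$. The map $v$ is locally H\"older continuous with exponent $\frac12$. So for $\sigma:=c(r'-r)^2$ and $x\in B_r$ we have $B_\sigma(x)\subset B_{r'}$ and $B_\sigma(u(x))\subset u(B_{r'})$. The norm of the maximal operator on $L^q$ is bounded uniformly for $q\ge2$. Moreover, $u$ preserves measure and $a(v)\circ u=a(u)$. Thus Step 1 and \eqref{zeta} give
\[
\|m\|_{L^q(B_r)}\le\frac{C}{(r'-r)^4}+C\|a\|_{L^q(B_{r'})}\le\frac{C}{(r'-r)^4}+\tfrac12\|m\|_{L^q(B_{r'})},
\]
with $C$ independent of $q\ge2$. These norms are finite, so \eqref{iter} applies. Letting $q\to\infty$, we find $m\in L^\infty(B_R)$.

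Hence $u$ is locally bi-Lipschitz, $u\in W^{2,2}_\loc$ and $\Pi\in W^{1,2}_\loc$. The series with the terms \eqref{telescope} now converges locally uniformly in $x$. So $\tilde\zeta$ is continuous, and therefore $\Pi$ is continuous.

\emph{Step 3: the differentiated equation.} We work near a point $x_0$ and normalize $\Pi(x_0)=0$. Then $|\Pi|\le\frac12$ near $x_0$. We differentiate the weak form $\int(F-\Pi\cof F):\nabla\varphi=\int f\cdot\varphi$ with respect to $x_l$. For $\varphi=\hat\varphi\circ u$ one has $\cof F:\nabla\varphi=(\dv\hat\varphi)\circ u$. So the term containing $\partial_l\Pi$ vanishes if $\hat\varphi$ is solenoidal. By the same identity and the constraint, $w:=(\partial_lu)\circ v\in W^{1,2}_\loc$ is solenoidal. We obtain
\begin{equation}\label{linear}
\int\mathbb A\nabla w:\nabla\hat\varphi=\int g:\nabla\hat\varphi
\end{equation}
for all solenoidal $\hat\varphi\in W^{1,2}$ supported near $u(x_0)$. The coefficients, to be evaluated at $v(y)$, are
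\[
\mathbb AP:Q=\big(PF-\Pi\cof(PF)\big):(QF),\qquad g=-f\otimes\partial_lu .
\]
They are bounded, and $\mathbb AP:P\ge\frac12|PF|^2\ge c|P|^2$.

Let $\xi$ be a cut-off function between concentric discs $B_s(y)$ and $B_{2s}(y)$, and let $\bar w$ be the mean value of $w$ on the annulus between them. As in \cite{KR}, we test \eqref{linear} with $\xi^2(w-\bar w)-\B(\nabla(\xi^2)\cdot(w-\bar w))$, where $\B$ is taken on the annulus. Poincar\'e's inequality gives
\[
\int_{B_s(y)}|\nabla w|^2\le C\int_{B_{2s}(y)\setminus B_s(y)}|\nabla w|^2+Cs^2 .
\]
By hole filling and Morrey's lemma, $w$ is H\"older continuous. Hence $\mathbb A$ is continuous.

We now use the interior theory of linear Stokes systems of the form \eqref{linear} (see \cite{GM,DK}). If $\mathbb A$ is continuous and $g\in L^q$, $2\le q<\infty$, then $\nabla w\in L^q_\loc$. If $\mathbb A,g\in C^{j,\gamma}$, then $\nabla w\in C^{j,\gamma}_\loc$. The first statement and \eqref{pressure} give $u\in W^{2,q}_\loc$ and $\Pi\in W^{1,q}_\loc$. By the second, $u\in C^{j+1,\gamma}$ and $\Pi,f\in C^{j,\gamma}$ imply $u\in C^{j+2,\gamma}$ and $\Pi\in C^{j+1,\gamma}$. The theorem follows by induction.
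\end{proof}

For Theorem \ref{apriori} we need a maximum principle which allows for a bounded force.

\begin{lem}\label{maximum}
Let $V$ be a bounded open set, $w\in\XX(V)\cap W^{2,4}_\loc(V)$ and $z\in W^{1,4}_\loc(V)\cap W^{1,1}(V)$. With $m$ and $N$ referring to $w$, assume that $|\nabla z+N|\le K\sqrt m$ and $K^2\int_Vm\le1$. Let $\sigma\le1$, and let $V'$ be a measurable set with $B_\sigma(x)\subset V$ for all $x\in V'$. Then
\[
\int_{V'}(z-k)_+^2\le C|V|,\qquad\text{where}\quad k:=C\sigma^{-2}\|z\|_{W^{1,1}(V)}
\]
and $C$ is an absolute constant.
\end{lem}
\begin{proof}
Let $x\in V'$. By Fubini's theorem there is $s\in(\sigma/2,\sigma)$ such that $z\le k$ on the boundary of $B:=B_s(x)$. Put $\varphi:=(e^{2(z-k)}-1)_+\in W^{1,2}_0(B)$. By \eqref{sign} and $m\ge2$,
\[
-\int_B\frac Nm\cdot\nabla\varphi=\int_B\frac{mY-N\cdot\nabla m}{m^2}\,\varphi\le\frac12\int_B\frac{|N|^2}m\,\varphi .
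\]
Write $-N=\nabla z+g$, where $|g|^2\le K^2m$. We have
\[
2(\nabla z+g)\cdot\nabla z-\tfrac12|\nabla z+g|^2\ge|\nabla z|^2-|g|^2 .
\]
Therefore $\psi:=(e^{z-k}-1)_+$ satisfies $\int_B|\nabla\psi|^2/m\le K^2\int_B(1+\psi)^2$. The Sobolev inequality and H\"older's inequality give
\[
4\pi\int_B\psi^2\le\Big(\int_B|\nabla\psi|\Big)^2\le K^2\int_Bm\int_B(1+\psi)^2\le2|B|+2\int_B\psi^2 .
\]
Hence $\int_{B_{\sigma/2}(x)}(z-k)_+^2\le\int_B\psi^2\le\pi\sigma^2$. We sum this over a maximal $\sigma/2$-separated subset of $V'$, which has at most $C|V|\sigma^{-2}$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
By Theorem \ref{regular}, $u$ and $v$ are locally in $W^{2,q}$ for all $q<\infty$. Constants now depend only on $R$, $K$ and $d$. Put $H(r):=1+\|m\|_{L^2(B_r)}$.

\emph{Step 1: the solenoidal test field.} Let $R/2\le s<s'\le2R$. Choose $\xi\in C_0^\infty(B_{s'})$ with $0\le\xi\le1$, $\xi=1$ on $B_s$ and $|\nabla\xi|\le2/(s'-s)$. The function $\nabla(\xi^2)\cdot\nabla^\perp\theta=\dv(\xi^2\nabla^\perp\theta)$ has mean value zero on $B_{s'}$. Let $b\in W^{1,2}_0(B_{s'})$ be its Bogovskii solution. By \eqref{coercive},
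\[
\|b\|_{W^{1,2}}\le\frac C{s'-s}\Big(\int\xi^2X\Big)^{1/2}.
\]
The field $\varphi:=\xi^2\nabla^\perp\theta-b$ from \eqref{test} is solenoidal and compactly supported. So the pressure drops out of \eqref{pressure}, and $\int F^\top(\Delta u+f)\cdot\varphi=0$. We insert this into \eqref{bernstein} and use $Y=\dv N$ and $F^\top\Delta u=\dv(F^\top F-\frac12m\Id)$. This yields
\[
\int\xi^2X=-\int\big(F^\top F-\tfrac12m\Id\big):\nabla b-\int f\cdot F\varphi+\int\xi\,\nabla\xi\cdot N .
\]
By \eqref{coercive}, each term on the right is at most $C(s'-s)^{-1}H(s')(\int\xi^2X)^{1/2}$. Consequently,
\begin{equation}\label{cacc}
\int_{B_s}X\le\frac{C\,H(s')^2}{(s'-s)^2}.
\end{equation}

\emph{Step 2: the bound for $H$.} Let $R\le r<r'\le2R$, $\rho:=(r'-r)/2$ and $V:=B_{r+\rho}$. Normalize $\Pi$ to have mean value zero on $B_{r'}$. Testing \eqref{pressure} with $\B\Pi$ shows $\|\Pi\|_{L^2(B_{r'})}\le CH(r')$. By \eqref{zeta}, \eqref{coercive} and \eqref{inverse},
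\[
|\nabla\zeta|+|\nabla\tilde\zeta|\circ u\le C\sqrt m\,\big(\sqrt X+K\big).
\]
Since $\int_Vm\le1$, estimate \eqref{cacc} gives
\[
\|\zeta\|_{W^{1,1}(V)}+\|\tilde\zeta\|_{W^{1,1}(u(V))}\le C\rho^{-1}H(r').
\]
For $x\in B_r$, the disc $B_d(u(x))$ lies in $u(B_{3R})$, where the Dirichlet integral of $v$ is at most $1$. By \eqref{CL} for $v$, there is $\sigma=e^{-C/\rho^2}$ such that $B_\sigma(u(x))\subset u(V)$ and $B_\sigma(x)\subset V$ for all $x\in B_r$.

We apply Lemma \ref{maximum} to $(u,\zeta)$ on $V$ and to $(v,\tilde\zeta)$ on $u(V)$. By the last identity in \eqref{zeta},
\[
m\le e^{C/\rho^2}H(r')+h\quad\text{in }B_r,\qquad\text{where }\|h\|_{L^2(B_r)}\le C .
\]
Multiply by $m$ and integrate over $B_r$. Using $\int_{B_r}m\le1$, we find $H(r)^2\le e^{C/\rho^2}H(r')$. Thus
\[
\log H(r)\le\tfrac12\log H(r')+\frac C{(r'-r)^2}.
\]
By \eqref{iter}, $H(R)\le C$. Now \eqref{cacc} with $s=R/2$ and $s'=R$ proves the theorem.
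\end{proof}

\section{Interior regularity}

Let $\Omega\subset\R^2$ be open and $f\in L^\infty(\Omega)$. We call $u\in W^{1,2}_\loc(\Omega)$ a \emph{local minimizer} if $\det\nabla u=1$ a.e.\ and
\[
E(u;B)\le E(w;B)
\]
for all discs $B$ with $\overline B\subset\Omega$ and all $w\in u+W^{1,2}_0(B)$ with $\det\nabla w=1$ a.e.

\begin{thm}\label{main}
Let $u$ be a local minimizer and let $\Sigma$ be its branch set, which is discrete. Then $u\in W^{2,q}_\loc(\Omega\setminus\Sigma)$ for all $q<\infty$. Near each point of $\Omega\setminus\Sigma$ the system \eqref{system} holds with a pressure $\Pi\in W^{1,q}$. If $f\in C^{k,\gamma}_\loc(\Omega)$ with $k\ge0$ and $0<\gamma<1$, then $u\in C^{k+2,\gamma}_\loc(\Omega\setminus\Sigma)$. In particular, $u$ is smooth in $\Omega\setminus\Sigma$ if $f$ is smooth.
\end{thm}

\begin{proof}
Let $0\in\Omega\setminus\Sigma$ and $K:=1+\|f\|_\infty$. Choose $R\le1$ so small that $B:=B_{4R}$ has the following properties: $\overline{2B}\subset\Omega$, $u$ is injective on a neighborhood of $\overline{2B}$, and
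\begin{equation}\label{small}
K^2\int_B|\nabla u|^2<1 .
\end{equation}
Let $u_k$ be given by Theorem \ref{density} with $p=2$. Changing $u_k$ far away from $B$, we may assume $u_k\in\DD_{L_k}$, with a period square $T_k\supset\overline{2B}$. Put $P(y):=\sqrt{1+|y|^2}-1$ and, for $\kappa>0$,
\begin{align*}
J(w)&:=E(w;B)+\int_BP(w-u),\\
J_{k,\kappa}(w)&:=J(w)+\int_{T_k\setminus B}\tfrac12|\nabla w|^2+\kappa P(w-u_k).
\end{align*}

\emph{Step 1: regular solutions of the penalized problem.} Fix $k$. By Poincar\'e's inequality, $J_{k,\kappa}$ is bounded below and coercive on $W^{1,2}(T_k)$, uniformly for $\kappa\ge\kappa_0(k)$. Fix such a $\kappa$ and let $J_*$ be the infimum of $J_{k,\kappa}$ over $\DD_{L_k}$. Choose $w_j\in\DD_{L_k}$ with $J_{k,\kappa}(w_j)\le J_*+j^{-2}$, and let $w_j^t$ be the flow from Theorem \ref{wang}. Since $|\nabla P|\le1$, \eqref{dissipation} gives
\[
\frac d{dt}J_{k,\kappa}(w_j^t)\le-\int_{T_k}X(w_j^t)+(K+\kappa)\int_{T_k}\sqrt{X(w_j^t)}\le-\frac12\int_{T_k}X(w_j^t)+C(k,\kappa).
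\]
We integrate over $(0,1/j)$ and use $J_{k,\kappa}(w_j^t)\ge J_*$. This provides $t_j\in(0,1/j)$ such that the maps $w_j^{t_j}$ still form a minimizing sequence and $\int_{T_k}X(w_j^{t_j})$ is bounded.

By Lemma \ref{compact}, a subsequence converges in $W^{1,q}(T_k)$ for all $q<\infty$ to a map $w_{k,\kappa}$. The inverse maps are bounded in $W^{1,q}_\loc$ as well, so the limit is a homeomorphism. Thus $w_{k,\kappa}\in\XX(\R^2)$ and
\begin{equation}\label{comparison}
J_{k,\kappa}(w_{k,\kappa})=J_*\le J_{k,\kappa}(u_k).
\end{equation}
Let $\Phi_\tau$ be the flow of a solenoidal field in $C_0^\infty(B)$, extended periodically. Then $w_j^{t_j}\circ\Phi_\tau\in\DD_{L_k}$, and hence $J_{k,\kappa}(w_{k,\kappa}\circ\Phi_\tau)\ge J_*$. Differentiating at $\tau=0$, we see that $w_{k,\kappa}$ is an equilibrium in $B$ with the force $f-\nabla P(w_{k,\kappa}-u)$. This force is bounded by $K$, independently of $k$ and $\kappa$.

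\emph{Step 2: convergence to $u$.} For fixed $k$, \eqref{comparison} shows that $w_{k,\kappa}$ is bounded in $W^{1,2}(T_k)$ and that $\int_{T_k\setminus B}P(w_{k,\kappa}-u_k)\to0$ as $\kappa\to\infty$. So $w_{k,\kappa}\rightharpoonup u_k$ in $W^{1,2}(T_k\setminus\overline B)$. By the lower semicontinuity of the Dirichlet integral on this set, \eqref{comparison} gives $\limsup_\kappa J(w_{k,\kappa})\le J(u_k)$. Using also the compactness of the trace operator, we choose $\kappa_k$ so that $\hat w_k:=w_{k,\kappa_k}$ satisfies
\[
J(\hat w_k)\le J(u_k)+\tfrac1k,\qquad\|\hat w_k-u_k\|_{L^2(\partial B)}\le\tfrac1k .
\]
Then $\hat w_k$ is bounded in $W^{1,2}(B)$. Let $w$ be the weak limit of a subsequence. It has the same trace as $u$, and $\det\nabla w=1$ by the weak continuity of the Jacobian. By the minimality of $u$,
\[
E(w;B)+\int_BP(w-u)\le\liminf_kJ(\hat w_k)\le\limsup_kJ(\hat w_k)\le E(u;B)\le E(w;B).
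\]
Hence $w=u$ and $\int_B|\nabla\hat w_k|^2\to\int_B|\nabla u|^2$. By \eqref{CL}, the maps $\hat w_k$ also converge locally uniformly in $B$.

\emph{Step 3: conclusion.} Since $u$ is injective on $B$, the sets $u(\overline{B_{2R}})$ and $u(\partial B_{3R})$ have a positive distance $2d$. By Step 2 and \eqref{small}, the equilibria $\hat w_k$ satisfy the assumptions of Theorem \ref{apriori} for large $k$, with the same $R$, $K$ and $d$. Therefore $\int_{B_{R/2}}X(\hat w_k)$ is bounded, and Lemma \ref{compact} shows $u\in\XX(B_{R/2})$. Comparing $u$ with $u\circ\Phi_\tau$ gives \eqref{inner}. Thus $u$ is an equilibrium in $B_{R/2}$ with force $f$, and Theorem \ref{regular} yields all assertions.
\end{proof}

\begin{cor}\label{dirichlet}
Let $\Omega$ be bounded and $f\in L^\infty(\Omega)$. Let $u_0$ be an area-preserving $W^{1,2}$-homeomorphism on a neighborhood of $\overline\Omega$. Then $E(\cdot\,;\Omega)$ attains its minimum among the maps $u\in u_0+W^{1,2}_0(\Omega)$ with $\det\nabla u=1$. Every minimizer is a $C^1$-diffeomorphism of $\Omega$ onto its image, and it is smooth in $\Omega$ if $f$ is smooth.
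\end{cor}
\begin{proof}
Existence follows by the direct method. Extend a minimizer $u$ by $u_0$ to a bounded open set $\Omega'\supset\overline\Omega$ whose closure lies in the domain of $u_0$. The extension is in $W^{1,2}$ and has Jacobian $1$. By \cite{IS} it is open and has positive local degree at every point.

Suppose that two points of $\Omega'$ have the same image. Then all points of some open set have at least two preimages. One of these points $y$ lies outside the nowhere dense set $u_0(\partial\Omega')$, and so
\[
2\le\deg(u,\Omega',y)=\deg(u_0,\Omega',y)\le1 .
\]
This contradiction shows that $u$ is injective. Hence $\Sigma=\emptyset$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
By the inverse function theorem, $u$ is not $C^1$ near any point of $\Sigma$. So Theorem \ref{main} identifies the singular set exactly. This set can be non-empty. Take $\Omega=D$ and the boundary values of the double covering $x\mapsto x^2/(\sqrt2\,|x|)$, which is studied in \cite{BOP,Bevan}. Extended by this formula, every admissible map is a proper map of the plane of degree two. It must have a branch point, since a proper local homeomorphism of the plane is injective.
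\end{rem}

\begin{thebibliography}{99}
\bibitem{Ball77} J.~M.~Ball, Convexity conditions and existence theorems in nonlinear elasticity, Arch. Rational Mech. Anal. 63 (1977), 337--403.
\bibitem{Ball02} J.~M.~Ball, Some open problems in elasticity, in: Geometry, Mechanics, and Dynamics, Springer, 2002, 3--59.
\bibitem{BOP} P.~Bauman, N.~C.~Owen, D.~Phillips, Maximum principles and a priori estimates for an incompressible material in nonlinear elasticity, Comm. Partial Differential Equations 17 (1992), 1185--1212.
\bibitem{Bevan} J.~Bevan, On double-covering stationary points of a constrained Dirichlet problem, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 391--411.
\bibitem{Bre} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm. Pure Appl. Math. 44 (1991), 375--417.
\bibitem{Caf} L.~A.~Caffarelli, Boundary regularity of maps with convex potentials II, Ann. of Math. 144 (1996), 453--496.
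\bibitem{CK} N.~Chaudhuri, A.~L.~Karakhanyan, On derivation of Euler--Lagrange equations for incompressible energy-minimizers, Calc. Var. Partial Differential Equations 36 (2009), 627--645.
\bibitem{CL} M.~Cicalese, G.~P.~Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, Arch. Ration. Mech. Anal. 206 (2012), 617--643.
\bibitem{Del} P.~Delano\"e, Classical solvability in dimension two of the second boundary-value problem associated with the Monge--Amp\`ere operator, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 443--457.
\bibitem{DK} H.~Dong, D.~Kim, $L_q$-estimates for stationary Stokes system with coefficients measurable in one direction, Bull. Math. Sci. 9 (2019).
\bibitem{Duren} P.~L.~Duren, Theory of $H^p$ Spaces, Academic Press, 1970.
\bibitem{Ecker} K.~Ecker, Regularity Theory for Mean Curvature Flow, Birkh\"auser, 2004.
\bibitem{EG} L.~C.~Evans, R.~F.~Gariepy, On the partial regularity of energy-minimizing, area-preserving maps, Calc. Var. Partial Differential Equations 9 (1999), 357--372.
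\bibitem{Galdi} G.~P.~Galdi, An Introduction to the Mathematical Theory of the Navier--Stokes Equations, 2nd ed., Springer, 2011.
\bibitem{GM} M.~Giaquinta, G.~Modica, Non linear systems of the type of the stationary Navier--Stokes system, J. Reine Angew. Math. 330 (1982), 173--214.
\bibitem{Giusti} E.~Giusti, Direct Methods in the Calculus of Variations, World Scientific, 2003.
\bibitem{HK} S.~Hencl, P.~Koskela, Lectures on Mappings of Finite Distortion, Lecture Notes in Math. 2096, Springer, 2014.
\bibitem{HP} S.~Hencl, A.~Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, J. Eur. Math. Soc. 20 (2018), 597--656.
\bibitem{IKO} T.~Iwaniec, L.~V.~Kovalev, J.~Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, Arch. Ration. Mech. Anal. 201 (2011), 1047--1067.
\bibitem{IS} T.~Iwaniec, V.~\v Sver\'ak, On mappings with integrable dilatation, Proc. Amer. Math. Soc. 118 (1993), 181--188.
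\bibitem{Kar} A.~L.~Karakhanyan, Sufficient conditions for regularity of area-preserving deformations, Manuscripta Math. 138 (2012), 463--476.
\bibitem{KR} M.~K\v repela, M.~R\r u\v zi\v cka, Solenoidal difference quotients and their application to the regularity theory of the $p$-Stokes system, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem{MMS} D.~Matthes, R.~J.~McCann, G.~Savar\'e, A family of nonlinear fourth order equations of gradient flow type, Comm. Partial Differential Equations 34 (2009), 1352--1397.
\bibitem{Moser} J.~Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120 (1965), 286--294.
\bibitem{Pom} Ch.~Pommerenke, Boundary Behaviour of Conformal Maps, Springer, 1992.
\bibitem{Urb} J.~Urbas, On the second boundary value problem for equations of Monge--Amp\`ere type, J. Reine Angew. Math. 487 (1997), 115--124.
\bibitem{Wang} M.-T.~Wang, Deforming area preserving diffeomorphism of surfaces by mean curvature flow, Math. Res. Lett. 8 (2001), 651--661.
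\bibitem{Wente} H.~C.~Wente, An existence theorem for surfaces of constant mean curvature, J. Math. Anal. Appl. 26 (1969), 318--344.
\end{thebibliography}

\end{document}
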